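\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Optimal Regularity of Isometric Embeddings]
{Optimal regularity for \\ co-dimension one isometric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the boundary of a convex body in $\R^{n+1}$, $n\geq2$,
and suppose that its intrinsic metric is Riemannian of class $C^{2+s}$,
$0<s\leq2$. We prove that $\Sigma$ is of class $C^{1,s/2}$, with a bound
depending only on the diameter and on the $C^s$ norm of the scalar
curvature. Thus a closed convex hypersurface is at least half as smooth
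as its metric. No smoothness of $\Sigma$ is assumed. The exponent $s/2$
is optimal for every $n$ and every $s<2$. In particular, the mean
curvature cannot be bounded in terms of three derivatives of the metric,
which answers a question of Li and Weinstein. When the scalar curvature
is positive there is no loss: a $C^{m,\alpha}$ metric, $m\geq2$, has only
$C^{m,\alpha}$ convex embeddings. The estimates come from a maximum
principle for chords which does not differentiate the Gauss equation.
\end{abstract}
\maketitle

\section{Introduction}

The problem raised by H.~Weyl in~\cite{weyl} is to realize a positively
curved metric on $\S^2$ by a convex surface in $\R^3$. Alexandrov
\cite{alex48} constructed such a surface for every metric of non-negative
curvature, however rough. The remaining part of the problem makes sense
in every dimension: \emph{How smooth must a closed convex hypersurface
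be, given the smoothness of its intrinsic metric?}

For surfaces of positive curvature the answer is known. Following the work
of Nirenberg~\cite{nirenberg}, Pogorelov~\cite{pogorelov} and
Heinz~\cite{heinz}, it was shown that a $C^{m,\alpha}$ metric, $m\geq2$,
gives a $C^{m,\alpha}$ surface; see~\cite{sabitov,ns}, and
also~\cite{lu}. When the curvature is allowed to vanish, Guan and
Li~\cite{guanli} and Hong and Zuily~\cite{hongzuily} obtained a $C^{1,1}$
surface from a $C^4$ metric. More regularity is available under additional
hypotheses at the zeros of the curvature; see~\cite{jiang,lisu}. At the
other end of the scale, bounded curvature gives a $C^1$
surface~\cite{alex42}.

Li and Weinstein~\cite{lw} extended the estimate of~\cite{guanli} to all
dimensions. They bounded the mean curvature $H$ of a closed convex $C^4$
hypersurface in terms of its diameter, its scalar curvature $R$, and
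$\Delta R$. Two questions remain. The first, stated
in~\cite[Remark~1]{lw}, is whether three derivatives of the metric would
suffice. The second is whether the estimate holds for hypersurfaces not
already known to be smooth. For $n=2$ one can approximate the metric and
solve Weyl's problem. For $n\geq3$ this is not possible, since most nearby
metrics have no embedding in co-dimension one.

The main result of this paper, Theorem~\ref{thm:main}, gives the optimal
regularity for metrics with between two and four derivatives, in all
dimensions. Together with Theorem~\ref{thm:sharp}, it settles both
questions.

A \emph{convex isometric embedding} of $(\S^n,g)$ is an isometry onto the
boundary $\Sigma$ of a convex body $K\subset\R^{n+1}$ with non-empty
interior, where $\Sigma$ carries its length metric. We write $C^{2+s}$ for
$C^{2,s}$ if $0<s\leq1$, and for $C^{3,s-1}$ if $1<s\leq2$. For $s\leq1$,
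let $[R]_s$ be the H\"older seminorm of $R$ with respect to the distance
of $g$. For $s>1$, let it be the least constant such that
\[
 |R(\exp_Pv)-R(P)-dR_P(v)|\leq[R]_s|v|^s
 \quad\text{for all $P$ and $v$.}
\]
It is finite when $g\in C^{2+s}$. The diameter of $g$ is denoted by $d$.

\begin{thm}\label{thm:main}
Let $n\geq2$ and $0<s\leq2$. Let $\Sigma$ be the image of a convex
isometric embedding of a metric $g\in C^{2+s}$ on $\S^n$. Then $\Sigma$ is
of class $C^{1,s/2}$, and its outer unit normal satisfies
\begin{equation}\label{eq:main}
 |N(P)-N(Q)|\leq C\left(\frac{|P-Q|}{d}\right)^{s/2},
\end{equation}
where $C$ depends only on $n$, $s$, and an upper bound for
$d^2\sup R+d^{2+s}[R]_s$.
\end{thm}

\begin{rem}
For $s=2$ the theorem bounds $H$. For $C^4$ hypersurfaces this is due to Li
and Weinstein, whose constant is explicit and involves only a one-sided
bound on $\Delta R$. The gain here is that $\Sigma$ may be any closed
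convex hypersurface. For $s<2$ the theorem appears to be new even when
$n=2$.
\end{rem}

\begin{thm}\label{thm:sharp}
Let $n\geq2$, $0<s<2$ and $s/2<\beta\leq1$. There are smooth metrics $g_j$
on $\S^n$, converging in $C^{2+s}$ to a metric $g$, and smooth convex
isometric embeddings of the $g_j$, such that $\sup H_j\to\infty$. Their
images converge to the image of a convex isometric embedding of $g$ which
is not of class $C^{1,\beta}$.
\end{thm}

In particular, no $C^{3,\alpha}$ norm of the metric with $\alpha<1$
controls $H$. We make no claim of optimality at $s=2$.

When $n=2$, Alexandrov's theorem supplies the embedding. It is not a
doubly covered planar domain, since the curvature of such a domain is
concentrated on a null set. It is unique by Pogorelov's
theorem~\cite{pogorelov}. We therefore have:

\begin{cor}
For $0<s\leq2$, every $C^{2+s}$ metric of non-negative curvature on $\S^2$
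is realized by a convex surface of class $C^{1,s/2}$. For $s<2$ the
exponent cannot be increased.
\end{cor}

The loss of derivatives is caused only by the zeros of the scalar
curvature.

\begin{thm}\label{thm:positive}
Let $n\geq2$, $m\geq2$ and $0<\alpha<1$. Let $\Sigma$ be the image of a
convex isometric embedding of a metric $g\in C^{m,\alpha}$ with $R>0$.
Then $\Sigma$ is of class $C^{m,\alpha}$. Its second fundamental form is
bounded in $C^\alpha$ in terms of $n$, $\alpha$, $d$, $\min R$, $\sup R$
and $[R]_\alpha$.
\end{thm}

\begin{rem}
For $n=2$ this is the classical result recalled above. For $n\geq3$, Li and
Weinstein proved the corresponding a priori estimate when $m\geq4$.
Theorem~\ref{thm:positive} is close to the interior theory of the
non-degenerate $\sigma_2$ equation; see~\cite{guanqiu,mooney,cjz}. We
include it because it follows from the same inequality as
Theorem~\ref{thm:main}.
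\end{rem}

The proofs use the equation $\sigma_2=R/2$ at three points: the ends of a
chord of $\Sigma$, and the point of $\Sigma$ above an interior point of the
chord. We compare the depth of the interior point with the product of its
distances to the two ends. At an extremal chord, one sphere is tangent to
$\Sigma$ at both ends, and this gives the right sign to the terms produced
by the rotation of the normal. The argument is related to the concavity
maximum principles of~\cite{korevaar,all} and to the inscribed ball
estimate of~\cite{alm}. The use of a weight depending on $|X|^2$ is taken
from~\cite{guanli,lw}. The examples use the anisotropic scaling of Wang's
counterexamples for the Monge--Amp\`ere equation~\cite{wang}.

Section~\ref{sec:gauss} establishes the Gauss equation on a general convex
hypersurface, and Section~\ref{sec:chords} proves the maximum principle.
Theorems~\ref{thm:main}, \ref{thm:positive} and~\ref{thm:sharp} are proved
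in Sections~\ref{sec:weyl}, \ref{sec:converge} and~\ref{sec:examples}
respectively.

\section{The Gauss Equation on a Convex Hypersurface}\label{sec:gauss}

Until Section~\ref{sec:examples}, $\Sigma=\partial K$ is as in
Theorem~\ref{thm:main}. We identify $\S^n$ with $\Sigma$, scale so that
$d=1$, and put $f=R/2$.

For a quadratic form $A$ on a Euclidean space, let
$\sigma_2(A)=\frac12\bigl((\tr A)^2-\tr A^2\bigr)$. On semi-definite forms,
$\sigma_2^{1/2}$ is concave and increasing. If $A,D\geq0$, $A\neq0$, and
$L$ is linear, then
\begin{equation}\label{eq:algebra}
 \sigma_2(A\circ L)\leq\|L\|^4\sigma_2(A),\qquad
 \sigma_2(A+D)\geq\sigma_2(A)\Bigl(1+\frac{\tr D}{\tr A}\Bigr).
\end{equation}
The first inequality holds because $\sigma_2(A)$ is the trace of
$\Lambda^2A$. The second holds because every eigenvalue of $(\tr A)I-A$ is
at least $\sigma_2(A)/\tr A$.

Let $\mu_K$ be the curvature measure of $K$ which equals
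$\sigma_2\,d\mathcal H^n$ when $\Sigma$ is smooth. We use the following
facts.
\begin{itemize}
\item The measure $\mu_K$ is non-negative, locally determined, and weakly
continuous in $K$. Its mass is a constant multiple of the intrinsic volume
$V_{n-2}(K)$, and so is monotone under inclusion
\cite[Chapters~4 and~5]{schneider}.
\item Its absolutely continuous part has density $\sigma_2(A)$, where $A$
is the second fundamental form, defined almost everywhere by Alexandrov's
differentiability theorem~\cite{hug}.
\end{itemize}
We also use a theorem of Lebedeva and Petrunin~\cite{lp}: \emph{if smooth
closed $n$-manifolds with a uniform lower bound on sectional curvature
converge in the Gromov--Hausdorff sense without collapsing, then the
measures $R\,d\mathrm{vol}$ converge weakly.}

\begin{lemma}\label{lem:measure}
We have $\mu_K=f\,d\mathcal H^n$. In particular $f\geq0$, and
$\sigma_2(A)=f$ almost everywhere.
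\end{lemma}

\begin{proof}
Approximate $K$ by smooth convex bodies, and approximate $g$ in $C^2$ by
smooth metrics. Both sequences converge to $\Sigma$ with a lower curvature
bound. The measures $\frac12R\,d\mathrm{vol}$ tend to $\mu_K$ along the
first, and to $f\,d\mathcal H^n$ along the second. Apply the theorem of
Lebedeva and Petrunin to the sequence obtained by alternating the two.
\end{proof}

We say that a positive definite form $A$ \emph{supports} $K$ at
$P\in\Sigma$ if some $C^2$ hypersurface through $P$, with second
fundamental form $A$ at $P$, has $K$ on its convex side near $P$.

\begin{lemma}\label{lem:support}
There is a constant $\Lambda_K$ such that $\sigma_2(A)\leq\Lambda_K$ for
every supporting form $A$. If $A$ supports $K$ at a point $P$ where
$\Sigma$ is differentiable, then $\sigma_2(A)\leq f(P)$.
\end{lemma}

\begin{proof}
Take coordinates $(x,z)\in\R^n\times\R$ centered at $P$, with the $z$-axis
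along the inner normal of the supporting hypersurface. Let $0<A'<A$. Since
$K$ is convex, there is a convex function $\psi$ on $\R^n$, equal to
$\frac12A'(x,x)$ near $0$, such that $z>\psi(x)$ on $K\setminus\{P\}$. It
suffices to continue the paraboloid with small linear growth. For small
$t>0$ let
\begin{gather*}
 K_t=K\cap\{z\geq\psi+t\},\\
 S_t=\operatorname{int}K\cap\{z=\psi+t\},\qquad
 C_t=\Sigma\cap\{z\leq\psi+t\}.
\end{gather*}
The sets $S_t$ and $C_t$ shrink to $P$ as $t\to0$. The measures
$\mu_{K_t}$ and $\mu_K$ agree on $\Sigma\setminus C_t$, and the mass of
the first is at most that of the second. Hence
\[
 \int_{S_t}\sigma_2\,d\mathcal H^n\leq\int_{C_t}f\,d\mathcal H^n .
\]
For all but countably many $t$, radial projection from a fixed interior
point of $K$ maps $S_t$ onto a subset of full measure of $C_t$. Its
Jacobian is bounded in terms of $K$, and tends to $1$ if $\Sigma$ is
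differentiable at $P$. Let $t\to0$, and then $A'\to A$.
\end{proof}

The next lemma is a higher dimensional form of Alexandrov's
theorem~\cite{alex42}.

\begin{lemma}\label{lem:c1}
The hypersurface $\Sigma$ is of class $C^1$. The modulus of continuity of
$N$, and a positive lower bound for the radius of a ball contained in $K$,
depend only on $n$ and $\sup R$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_2\leq\Lambda$ for all supporting forms, where
$\Lambda\geq1$. We claim that if, in orthonormal coordinates centered at a
point of $K$,
\begin{equation}\label{eq:wedge}
 K\subset\{z\geq a|x_1|-\tau\},\qquad 0<a\leq1,
\end{equation}
then $\tau>\tau(a,\Lambda):=a\varepsilon/4$. Here $\varepsilon=e^{-k}/k$
and $k=C\sqrt\Lambda/a$, with $C$ a large absolute constant.

Suppose not. Put $w=\varepsilon e^{kx_2}$ and
\[
 \varphi=\frac a2\sqrt{x_1^2+w^2}+\frac{a\varepsilon}4|x|^2 .
\]
This function is strictly convex, and $|\nabla\varphi|\leq1$ for
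$|x|\leq1$. The minimum of $z-\varphi$ over $K$ is at most
$-a\varepsilon/2$. By~\eqref{eq:wedge}, at a minimum point we have
$2|x_1|\leq\sqrt{x_1^2+w^2}$, that is $x_1^2\leq w^2/3$. At that point
\[
 \varphi_{11}\varphi_{22}-\varphi_{12}^2
 \geq\frac{a^2k^2w^4}{4(x_1^2+w^2)^2}\geq\frac9{64}a^2k^2 .
\]
A translate of the graph of $\varphi$ thus supports $K$ with
$\sigma_2>\Lambda$. This contradiction proves the claim.

Let $K$ contain a ball of radius $r$ about $o$. Let $N_1,N_2$ be outer
normals at points $P_1,P_2$ with $h=|P_1-P_2|\leq r/2$. Then
$(N_1+N_2)\cdot(P_1-o)\geq r$, so $|N_1+N_2|\geq r$. Center the coordinates
at $P_1$, with $x_1$ along $N_1-N_2$ and $z$ along $-(N_1+N_2)$. The two
supporting half-spaces give~\eqref{eq:wedge} with $a=\frac12|N_1-N_2|$ and
$\tau=2h/r$. Taking $h=0$ and $\Lambda=\max\{1,\Lambda_K\}$, we see that
$\Sigma$ is $C^1$. By Lemma~\ref{lem:support} we may now take
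$\Lambda=\max\{1,\sup f\}$.

If $K$ has width $\tau$ in the direction $x_1$, then~\eqref{eq:wedge}
holds with $a=1$ and the origin at a point of $K$ where $z$ is least. So
every width of $K$ exceeds $\tau(1,\Lambda)$, and $K$ contains a ball of
radius $r=\tau(1,\Lambda)/(n+2)$ about its centroid. With this $r$, the
previous paragraph gives the modulus of continuity.
\end{proof}

\section{A Maximum Principle for Chords}\label{sec:chords}

Choose the origin so that $B_r(0)\subset K\subset\overline B_1(0)$, with
$r$ as in Lemma~\ref{lem:c1}. In this section $c$ and $C$ denote positive
constants depending only on $n$ and $\sup R$. Let $p$ be the gauge of $K$,
that is, the convex function homogeneous of degree one which equals $1$ on
$\Sigma$. We measure the depth of a point $Z\in K$ by
\[
 q(Z)=\frac{1-p(Z)}{W(Z)},\qquad W(Z)=2-|Z|^2 .
\]
For $X_1,X_2\in\Sigma$ and $\lambda\in[0,1]$, put $\lambda_1=\lambda$,
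$\lambda_2=1-\lambda$, and
\[
 Z=\lambda_1X_1+\lambda_2X_2,\qquad h=|X_1-X_2|,\qquad
 V=\lambda_1\lambda_2h^2 .
\]
Since $p$ is Lipschitz,
\begin{equation}\label{eq:lip}
 0\leq q(Z)\leq C\lambda_1\lambda_2h .
\end{equation}
For $h<r$ we also write $X_0=Z/p(Z)$, $N_i=N(X_i)$, and
\[
 \vartheta=|N_1-N_2|,\qquad
 \bar f=\Bigl(\lambda_1\sqrt{f(X_1)}+\lambda_2\sqrt{f(X_2)}\Bigr)^2 .
\]

\begin{prop}\label{prop:chord}
There are $h_0,k_0>0$, depending only on $n$ and $\sup R$, with the
following property. Let $\Phi$ be continuous, increasing and concave on
$[0,1]$ and smooth on $(0,1]$, with $\Phi(0)=0$. Suppose that
\[
 \Psi(X_1,X_2,\lambda)=q(Z)-\Phi(V)
\]
has a positive maximum, and that $h<h_0$ and $k:=\Phi'(V)>k_0$ at every
maximum point. Then at some maximum point
\begin{equation}\label{eq:chord}
 f(X_0)\geq\bigl(1+c(\gamma-C\vartheta)_+\bigr)\bar f+ckq,\qquad
 \gamma=\min\Bigl\{\frac12,\frac{h^2|\Phi''(V)|}{16k}\Bigr\}.
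\end{equation}
\end{prop}

\begin{proof}
In the definition of $q$, replace $p$ by the gauge of
$K_\eta=K+\eta\overline B_1$, which is $C^{1,1}$ away from the origin. We
keep the notation $p,q,\Psi$. As $\eta\to0$, the maximum points converge
along a subsequence to a maximum point of the original function. We work at
a maximum point for a small fixed $\eta$, and let $\eta\to0$ at the end.
There $0<\lambda<1$, $h>0$, and by concavity
\begin{equation}\label{eq:kv}
 kV\leq\Phi(V)\leq q\leq Ch .
\end{equation}
By Lemma~\ref{lem:c1}, both $\vartheta$ and $q$ are as small as we wish
when $h_0$ is small.

\medskip\noindent\emph{Step 1. First derivatives.}
Put
\[
 \nu=-\frac{\nabla q}{|\nabla q|},\qquad B=\frac{2k}{|\nabla q|},\qquad
 O=Z-\frac\nu B,\qquad e=\frac{X_1-X_2}h .
\]
Since $W\nabla q=-(\nabla p+q\nabla W)$, we have $ck\leq B\leq Ck$ and
$\nu\cdot Z\geq c$. Regarding $O$ as fixed, we have the identity
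\begin{equation}\label{eq:variance}
 V=\sum\lambda_i|X_i-O|^2-|Z-O|^2 .
\end{equation}
As $\nabla q=-2k(Z-O)$, the first variation of $\Psi$ equals that of
$-k\sum\lambda_i|X_i-O|^2$. Hence $X_i-O$ is normal to $\Sigma$ at $X_i$,
and $|X_1-O|=|X_2-O|$. By~\eqref{eq:variance} this distance is $\rho/B$,
where
\[
 \rho^2=1+\Theta,\qquad\Theta=B^2V .
\]
Now $(X_1-X_2)\cdot(X_1-O)=h^2/2>0$, while $(X_1-X_2)\cdot N_1\geq0$ by
convexity. So $X_1-O$ points outward, and likewise $X_2-O$. Therefore
\begin{equation}\label{eq:normals}
\begin{gathered}
 N_i=\frac B\rho(X_i-O),\qquad
 \nu=\rho\sum\lambda_iN_i,\qquad\vartheta=\frac{Bh}\rho,\\
 N_1\cdot e=-N_2\cdot e=\frac\vartheta2,\qquad
 \Theta=\rho^2\lambda_1\lambda_2\vartheta^2\leq\vartheta^2,\qquad
 |\nu\cdot e|\leq\vartheta .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2. Second derivatives.}
Near the chord, write $\Sigma$ as the graph of a convex function $u$, and
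$X_i=(x_i,u(x_i))$. Then $\Psi$ is a $C^{1,1}$ function of
$(x_1,x_2,u(x_1),u(x_2),\lambda)$. By Step~1 it is strictly increasing in
each $u(x_i)$. It is therefore semi-convex in $(x_1,x_2,\lambda)$.

By Jensen's lemma \cite[Lemma~A.3]{cil}, the maximum point is a limit of
points, avoiding any prescribed null set, at which $\nabla\Psi=o(1)$ and
$D^2\Psi\leq o(1)$. We may require that at these points $u$ be twice
differentiable at $x_1$ and $x_2$ with $\sigma_2=f$, and that $p$ be twice
differentiable at $Z$. The last condition excludes only a null set, because
$x_1\mapsto Z/|Z|$ is a local $C^1$ diffeomorphism. The matrices $D^2p(Z)$
are bounded. The matrices $D^2u(x_i)$ are bounded too, since they enter
$D^2\Psi$ with positive coefficients.

Pass to a subsequence. We obtain forms $A_i\geq0$ on $T_{X_i}\Sigma$ with
$\sigma_2(A_i)=f(X_i)$, and a limit of $D^2p/(W|\nabla q|)$, which we call
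$A_0$. This is a form on $\R^{n+1}$ with $A_0\geq0$ and $A_0(Z,\cdot)=0$.
The second order condition holds with these limits in place of the second
derivatives.

Consider a variation with $\dot X_i=a_i\in T_{X_i}\Sigma$ and with
$\dot\lambda$ arbitrary. Put
$z=\dot Z=\sum\lambda_ia_i+\dot\lambda he$. We have
$N_i\cdot\ddot X_i=-A_i(a_i,a_i)$ and $\dot V=-2\nu\cdot z/B$. When
we differentiate $\Psi$ twice using~\eqref{eq:variance}, the terms in
$\ddot Z$ cancel, and we find
\[
 0\geq D^2q(z,z)+2k|z|^2
 -2k\sum\lambda_i\Bigl(|a_i|^2-\frac\rho BA_i(a_i,a_i)\Bigr)
 +\frac{4|\Phi''|}{B^2}(\nu\cdot z)^2 .
\]
Differentiating $Wq=1-p$ gives
\[
 -W\,D^2q(z,z)=D^2p(z,z)-2q|z|^2+2(\nabla W\cdot z)(\nabla q\cdot z).
\]
Put $\delta=2q/(W|\nabla q|)$, which is comparable to $q$. Dividing the
second order condition by $|\nabla q|$, we obtain
\begin{multline}\label{eq:second}
 A_0(z,z)\geq\delta|z|^2-4|z||\nu\cdot z|
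 +B\Bigl(|z|^2-\sum\lambda_i|a_i|^2\Bigr)\\
 +\rho\sum\lambda_iA_i(a_i,a_i)+\frac{2|\Phi''|}{kB}(\nu\cdot z)^2 .
\end{multline}

\medskip\noindent\emph{Step 3. Two variations.}
The vectors $N_1,N_2,\nu,e$ lie in one plane. Let $J$ be a rotation by a
right angle in this plane, and let $T$ be its orthogonal complement. Put
$t=J\nu$ and $t_i=JN_i$. Identify each $T_{X_i}\Sigma=T\oplus\R t_i$
isometrically with $\nu^\perp=T\oplus\R t$, sending $t_i$ to $t$, and let
$\bar A=\sum\lambda_iA_i$. By concavity,
\begin{equation}\label{eq:concave}
 \sigma_2(\bar A)\geq\bar f .
\end{equation}
From now on $\sigma_2(A_0)$ and $\tr A_0$ refer to the restriction of $A_0$
to $\nu^\perp$.

First take $a_i=y+\rho\xi t_i$ and $\dot\lambda=0$, where $y\in T$ and
$\xi\in\R$. By~\eqref{eq:normals}, $z=y+\xi t$. Thus~\eqref{eq:second}
reads
\begin{equation}\label{eq:rotate}
 A_0(z,z)+B\Theta\xi^2\geq\delta|z|^2
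 +\rho\,\bar A(y+\rho\xi t,\,y+\rho\xi t).
\end{equation}

Next take $a_1=a_2=y\in T$ and $\dot\lambda=\xi/h$, so that $z=y+\xi e$.
Then $A_0(z,z)\geq B\xi^2-4\vartheta|z||\xi|$. Projection along $Z$ onto
$\nu^\perp$ preserves $A_0$ and moves $z$ by at most $C\vartheta|\xi|$. It
maps $T\oplus\R e$ onto $\nu^\perp$. Hence
\[
 A_0(z,z)\geq(1-C\vartheta)B(z\cdot t)^2-C\vartheta|z||z\cdot t|,
 \qquad z\in\nu^\perp .
\]
Write $a=A_0(t,t)$ and $b=\tr(A_0|_T)$. With
$\varepsilon=C\vartheta^2/B$, we conclude that on $\nu^\perp$
\begin{equation}\label{eq:slide}
 a\geq(1-C\vartheta)B,\qquad A_0+\varepsilon I\geq\frac B2\,t\otimes t .
\end{equation}
By~\eqref{eq:kv},
\begin{equation}\label{eq:small}
 \Theta\varepsilon=C\vartheta^2BV\leq C\vartheta^2q .
\end{equation}

Together, \eqref{eq:rotate}--\eqref{eq:small} give
$(1+2\Theta)A_0\geq(\delta-2\Theta\varepsilon)I>0$ on $\nu^\perp$. So at the
approximating points of Step~2, the second fundamental form of
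$\partial K_\eta$ at $Z/p(Z)$ is positive definite. A translate of $K$
touches $\partial K_\eta$ from inside at that point. Any smaller positive
definite form therefore supports $K$ at the nearest point of $\Sigma$, and
Lemma~\ref{lem:support} applies.

This second fundamental form is $p\,D^2p(Z)/|\nabla p|$, restricted to
$\nabla p^\perp$. The direction of $\nabla p$ differs from $\nu$ by $O(q)$,
and $pW|\nabla q|/|\nabla p|=1+O(q)$. Projecting along $Z$ and
using~\eqref{eq:algebra}, we get
\begin{equation}\label{eq:upper}
 \sigma_2(A_0)\leq f(Y)+Cq,
\end{equation}
where $Y\in\Sigma$ is within $\eta$ of $Z/p(Z)$.

\medskip\noindent\emph{Step 4. Comparison of $\sigma_2$.}
Let $v\in T$ be the off-diagonal block of $A_0$. Then
\[
 \sigma_2(A_0)=\sigma_2(A_0|_T)+Q,\qquad Q=ab-|v|^2\geq0 .
\]
The analogue of $Q$ for the semi-definite form
$A_0+\varepsilon I-\frac B2t\otimes t$ is also non-negative. As
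$\varepsilon\leq B/2$, this gives
\begin{equation}\label{eq:transverse}
 \frac B2\,b\leq Q+n\varepsilon\tr A_0 .
\end{equation}
For $k_0$ large, \eqref{eq:upper} and~\eqref{eq:transverse} imply
$\tr A_0\leq Ca$.

Let $A'$ be the form whose value at $y+\xi t$ is the left side
of~\eqref{eq:rotate} with $\xi$ replaced by $\xi/\rho$.
By~\eqref{eq:transverse}, \eqref{eq:small} and the inequality
$1+2\Theta\leq\rho^4$,
\begin{equation}\label{eq:above}
 \sigma_2(A')=\sigma_2(A_0|_T)+\frac{Q+B\Theta b}{\rho^2}
 \leq\rho^2\sigma_2(A_0)+C\vartheta^2q\tr A_0 .
\end{equation}
On the other hand, \eqref{eq:rotate} shows that
$A'=\rho\bar A+D+\frac\delta2I$ with $D\geq0$. Since
$\tr A'\geq\frac12\tr A_0$,
\begin{equation}\label{eq:below}
 \sigma_2(A')\geq\sigma_2(\rho\bar A+D)+\frac\delta4\tr A'
 \geq\sigma_2(\rho\bar A+D)+cq\tr A_0 .
\end{equation}
The last term of~\eqref{eq:below} absorbs the last term
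of~\eqref{eq:above}. Also $\tr A_0\geq ck$ by~\eqref{eq:slide}. Hence
\begin{equation}\label{eq:gain}
 \sigma_2(A_0)\geq\rho^{-2}\sigma_2(\rho\bar A+D)+ckq .
\end{equation}

\medskip\noindent\emph{Step 5. A third variation.}
Take $a_1=t_1$ and $a_2=-t_2$, and choose $\dot\lambda$ so that
$z\cdot e=0$. By~\eqref{eq:normals}, $z=\frac\vartheta2Je$. Thus
$|\nu\cdot z|\geq\vartheta/4$, and the last term of~\eqref{eq:second} is at
least $\gamma B$. Projecting along $Z$ shows that
$A_0(z,z)\leq C\vartheta^2\tr A_0\leq C\vartheta^2a$. So~\eqref{eq:second}
gives
\[
 \rho\bar A(t,t)\leq(1-\gamma)B+C\vartheta^2a .
\]
We have $A'(t,t)\geq(1-\vartheta^2)a$, $B\leq(1+C\vartheta)a$, and
$\delta\leq Ch\leq C\vartheta a$. It follows that
$D(t,t)\geq(\gamma-C\vartheta)a$. Moreover
$\tr(\rho\bar A)\leq\tr A'\leq Ca$. By~\eqref{eq:algebra}
and~\eqref{eq:concave},
\[
 \rho^{-2}\sigma_2(\rho\bar A+D)
 \geq\bigl(1+c(\gamma-C\vartheta)_+\bigr)\bar f .
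\]
Combine this with~\eqref{eq:gain} and~\eqref{eq:upper}. For $k_0$ large,
the term $Cq$ is absorbed by $ckq$. Letting $\eta\to0$
proves~\eqref{eq:chord}.
\end{proof}

\section{Weyl-Type Estimates for H\"older Scalar Curvature}\label{sec:weyl}

In this section we prove Theorem~\ref{thm:main}. Constants may now also
depend on $s$ and $[R]_s$. Since $B_r(0)\subset K\subset\overline B_1(0)$,
the intrinsic and Euclidean distances on $\Sigma$ are comparable.

The case $s\leq1$ is treated first. If $s>1$, then $|dR|\leq C$, and we may
use~\eqref{eq:main} with exponent $1/2$. This allows us to express the
regularity of $f$ extrinsically.

\begin{lemma}\label{lem:taylor}
Let $1<s\leq2$, and assume that Theorem~\ref{thm:main} holds with $s=1$.
For each $P\in\Sigma$ there is a vector $\ell$, with $|\ell|\leq C$, such
that
\[
 |f(Q)-f(P)-\ell\cdot(Q-P)|\leq C|Q-P|^s,\qquad Q\in\Sigma .
\]
\end{lemma}

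\begin{proof}
We may assume that $Q$ is near $P$. Let $\zeta\colon[0,l]\to\Sigma$ be a
minimizing unit speed geodesic from $P$ to $Q$, and let $\Pi$ be the
orthogonal projection onto $T_P\Sigma$. Along $\zeta|_{[0,t]}$, the normal
stays within $\theta=C\sqrt t$ of $N(P)$.

If $\Sigma$ is smooth, then $\zeta''=-\kappa N$ with $\kappa\geq0$.
Integrating $\zeta''\cdot N(P)$ gives $\int_0^t\kappa\leq C\theta$. Hence
the oscillation of $\Pi\zeta'$ on $[0,t]$ is at most $C\theta^2\leq Ct$.

In general, approximate $\Sigma$ in $C^1$ by smooth convex hypersurfaces.
For $t<l$, the arc $\zeta|_{[0,t]}$ is the only minimizing geodesic between
its ends. It is therefore a limit of minimizing geodesics of the
approximations, and the same bound holds.

Consequently $\zeta$ has an initial velocity $\iota(v)\in T_P\Sigma$,
where $v$ is its intrinsic initial direction, and
\[
 |\Pi(Q-P)-l\,\iota(v)|\leq Cl^2 .
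\]
Extend $\iota$ homogeneously. It preserves distances, because the ratio of
intrinsic to Euclidean distance tends to $1$ at $P$. So $\iota$ is a linear
isometry. The lemma follows from the definition of $[R]_s$, with
$\ell=\iota(\nabla f(P))$.
\end{proof}

\begin{lemma}\label{lem:average}
With the notation of Section~\ref{sec:chords}, and under the assumption of
Lemma~\ref{lem:taylor} if $s>1$, we have for $h<r/2$
\[
 f(X_0)-\bar f\leq C\bigl(V^{s/2}+q\bigr).
\]
\end{lemma}

\begin{proof}
First, $\sqrt f$ is H\"older continuous with exponent $s/2$. This is clear
for $s\leq1$. For $s>1$ we use Glaeser's argument~\cite{glaeser}. The
inequality $0\leq f(P)+df_P(v)+C|v|^s$, valid for all $v$, gives
$|df|\leq Cf^{1-1/s}$. Let $Q$ be at distance $l$ from $P$. If
$f(P)\leq l^s$, then $f(Q)\leq Cl^s$. Otherwise
\[
 \bigl|\sqrt{f(P)}-\sqrt{f(Q)}\bigr|\leq Cf(P)^{1/2-1/s}\,l\leq Cl^{s/2}.
\]
It follows that
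\[
 \sum\lambda_if(X_i)-\bar f
 =\lambda_1\lambda_2\bigl(\sqrt{f(X_1)}-\sqrt{f(X_2)}\bigr)^2
 \leq C\lambda_1\lambda_2h^s\leq CV^{s/2}.
\]

Assume by symmetry that $\lambda\leq\frac12$. By~\eqref{eq:lip},
$|X_1-X_0|\leq Ch$ and $|X_2-X_0|\leq C\lambda h$. Apply
Lemma~\ref{lem:taylor} at $X_0$. If $s\leq1$, its conclusion holds with
$\ell=0$. We obtain
\[
 f(X_0)-\sum\lambda_if(X_i)
 \leq\ell\cdot(X_0-Z)+C\lambda h^s+C(\lambda h)^s
 \leq Cq+CV^{s/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta=s/2$ and $\Phi(V)=MV^{(1+\beta)/2}$, with $M$ large. Suppose
that $\Psi$ has a positive maximum. At any maximum point,
\[
 M\lambda_1\lambda_2h^{1+\beta}\leq\Phi(V)<q\leq C\lambda_1\lambda_2h,
\]
so $h^\beta\leq C/M$. Also $k\geq\frac12MV^{(\beta-1)/2}\geq M/2$.
Proposition~\ref{prop:chord} and Lemma~\ref{lem:average} therefore give, at
some maximum point,
\[
 ckq\leq C\bigl(V^\beta+q\bigr).
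\]
For $M$ large this implies $kq\leq CV^\beta$. But
$kq\geq k\Phi(V)\geq\frac12M^2V^\beta$ and $V>0$, which is impossible for
$M$ large.

Hence $q(Z)\leq CV^{(1+\beta)/2}$ for all chords. By Lemma~\ref{lem:c1},
$\Sigma$ is covered by graphs of convex $C^1$ functions $u$, with bounded
gradient, over balls of uniform size. Taking $\lambda=\frac12$, we obtain
\[
 0\leq u(x+y)-u(x)-\nabla u(x)\cdot y
 \leq u(x+y)+u(x-y)-2u(x)\leq C|y|^{1+\beta}.
\]
Thus $\nabla u$ is bounded in $C^{0,\beta}$. This proves~\eqref{eq:main},
first for $s\leq1$ and then for $s>1$.
\end{proof}

\section{Positive Scalar Curvature and a Convergence Theorem}
\label{sec:converge}

When $R>0$ we can use the term in~\eqref{eq:chord} which comes from the
strict concavity of $\Phi$. Constants may now depend on $\min R$.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Take $s=\alpha$, $\kappa=\alpha/8$, and
\[
 \Phi(V)=M\Bigl(V-\frac{V^{1+\kappa}}{2(1+\kappa)}\Bigr).
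\]
Then $M/2\leq\Phi'\leq M$, and
$|\Phi''|/\Phi'\geq\frac\kappa2V^{\kappa-1}\geq\frac\kappa2h^{2\kappa-2}$.
Suppose that $\Psi$ has a positive maximum. At any maximum point,
\eqref{eq:lip} gives $h\leq C/M$. We have $\gamma\geq ch^{\alpha/4}$, while
$\vartheta\leq Ch^{\alpha/2}$ by Theorem~\ref{thm:main}. For $M$ large,
Proposition~\ref{prop:chord} and Lemma~\ref{lem:average} give
\[
 ch^{\alpha/4}\min f+cMq\leq C\bigl(h^\alpha+q\bigr),
\]
which is impossible. Hence $q\leq CV$, and as in Section~\ref{sec:weyl} the
local graph functions $u$ are bounded in $C^{1,1}$.

By Lemma~\ref{lem:measure}, they satisfy almost everywhere
\begin{equation}\label{eq:graph}
 \sigma_2\bigl(G^{-1/2}D^2u\,G^{-1/2}\bigr)^{1/2}
 =\bigl(f\,(1+|\nabla u|^2)\bigr)^{1/2},\qquad
 G=I+\nabla u\otimes\nabla u .
\end{equation}
The argument of $\sigma_2$ stays in a fixed compact set of semi-definite
matrices on which $\sigma_2>0$. On that set, $\sigma_2^{1/2}$ agrees with a
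concave uniformly elliptic operator, namely the infimum of its tangent
planes at points of the set. Regard $G$ and the right side as given
functions of $x$. The first is Lipschitz and the second is $C^\alpha$.
Being $C^{1,1}$, $u$ is a viscosity solution. The Evans--Krylov and
Caffarelli estimates \cite[Theorems~6.6 and~8.1]{cc}, followed by the
Schauder estimates, bound $u$ in $C^{2,\alpha}$.

Suppose now that $u\in C^{j,\alpha}$, with $2\leq j<m$. The induced metric
is $C^{j-1,\alpha}$ in graph coordinates. An isometry between two
$C^{j-1,\alpha}$ metrics is of class $C^{j,\alpha}$~\cite{taylor}. Since
$R\in C^{m-2,\alpha}$, it follows that $f\in C^{j-1,\alpha}$ in graph
coordinates. The Schauder estimates for~\eqref{eq:graph} give
$u\in C^{j+1,\alpha}$. The theorem follows by induction.
\end{proof}

As a consequence, the convergence theorem \cite[Theorem~3]{lw} holds with
two fewer derivatives.

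\begin{cor}
Let $\epsilon>0$, $m\geq2$ and $0<\alpha<1$. The set of metrics on $\S^n$
with $R\geq\epsilon$ which are realized by a convex hypersurface of class
$C^{m,\alpha}$ is closed in the space of $C^{m,\alpha}$ metrics.
\end{cor}

\begin{proof}
Let $g_j\to g$ be such metrics, realized by bodies $K_j$. These have
bounded diameter, and by Lemma~\ref{lem:c1} they contain balls of a fixed
radius. After translation, a subsequence converges to a convex body $K$
with non-empty interior. The length metrics of the boundaries converge, so
$\partial K$ is isometric to $(\S^n,g)$. Apply Theorem~\ref{thm:positive}.
\end{proof}

\section{Examples}\label{sec:examples}

In the examples, one principal curvature is large and all the others are
small. The curvature tensor involves only products of two distinct
principal curvatures, and it is nearly twice as regular as the normal.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
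Choose $a$ with $1+s/2<a<1+\beta$. Then choose a positive integer $m$ such
that
\[
 s':=2a-2-\frac2m>s,\qquad s'\neq1 .
\]
Note that $1<a<2$ and $s'<2$. Write $x=(x_1,y)\in\R\times\R^{n-1}$. For
small $\epsilon\geq0$ put
\[
 \tau=\bigl(\epsilon^2+x_1^2+|y|^{2m}\bigr)^{1/2},\qquad
 u_\epsilon=\tau^a .
\]
The function $\tau$ is the Euclidean norm of $(\epsilon,x_1,|y|^m)$. It is
therefore convex, and uniformly Lipschitz on bounded sets. So $u_\epsilon$
is convex, and it is smooth where $\tau>0$.

Let $\psi$ be a smooth even convex function with $\psi(z)=|z|$ for
$|z|\geq\frac12$, and let
\[
 \Sigma_\epsilon=\{(x,z)\colon u_\epsilon(x)+\psi(z)=1\}.
\]
These are closed convex hypersurfaces, smooth for $\epsilon>0$, and they
converge to $\Sigma_0$. Away from the points $(0,\pm1)$ they are uniformly
smooth. Near those points they are the graphs $z=\pm(1-u_\epsilon)$. The
mean curvature at $x=0$ is at least $a\epsilon^{a-2}$, which tends to
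infinity. Since $u_0(x_1,0)=|x_1|^a$, the hypersurface $\Sigma_0$ is not of
class $C^{1,\beta}$.

It remains to estimate the metrics near $x=0$. Write $u=u_\epsilon$. By
homogeneity under $(\epsilon,x_1,y)\mapsto(t\epsilon,tx_1,t^{1/m}y)$,
\[
 |\partial_{x_1}^i\partial_y^\mu u|\leq C_{i,\mu}\,\tau^{a-i-|\mu|/m}.
\]
In graph coordinates,
\[
 \Gamma_{ij}^k=\frac{u_ku_{ij}}{1+|\nabla u|^2},\qquad
 R_{ijkl}=\frac{u_{ik}u_{jl}-u_{il}u_{jk}}{1+|\nabla u|^2}.
\]
A non-zero component of the curvature has $i\neq j$ and $k\neq l$, so at
most two of its four indices equal $1$. Hence $|R_{ijkl}|\leq C\tau^{s'}$.
Each coordinate derivative costs at most a factor $\tau^{-1}$. Also
$|\Gamma|\leq C\tau^{-1}$ and $|\partial\Gamma|\leq C\tau^{-2}$. Therefore
\begin{equation}\label{eq:curv}
 |\nabla^j\Rm|\leq C\tau^{s'-j},\qquad j=0,1,2,
\end{equation}
uniformly in $\epsilon$.

If a tensor $S$ satisfies $|S|\leq C\tau^\sigma$ and
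$|\nabla S|\leq C\tau^{\sigma-1}$, where $0<\sigma<1$, then it is uniformly
$\sigma$-H\"older with respect to parallel transport along geodesics. To
see this on a geodesic of length $l$, use the first bound if $\tau\leq Cl$
along it, and the second bound otherwise. By~\eqref{eq:curv}, this applies
to $\Rm$ with $\sigma=s'$ if $s'<1$, and to $\nabla\Rm$ with $\sigma=s'-1$
if $s'>1$.

The manifolds $\Sigma_\epsilon$ thus have curvature bounded in $C^{s'}$.
Their diameters are bounded above and their volumes below. By Cheeger's
injectivity radius estimate, and the Schauder estimates for the Ricci
equation in harmonic coordinates, they have harmonic charts of uniform size
in which the metrics are bounded in $C^{2+s'}$; see~\cite{hh}. The
Cheeger--Gromov compactness theorem gives $\epsilon_j\to0$ and smooth
diffeomorphisms $\S^n\to\Sigma_{\epsilon_j}$ such that the induced metrics
$g_j$ converge in $C^{2+s}$ to a metric $g$. The length metrics of
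$\Sigma_{\epsilon_j}$ converge to that of $\Sigma_0$. Hence $\Sigma_0$ is
isometric to $(\S^n,g)$.
\end{proof}

\end{document}
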